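\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dbar}{\overline\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sol}{\mathrm{sol}}
\newcommand{\rad}{\mathrm{rad}}
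\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}

\title[Pointwise soliton resolution for mKdV]{Pointwise soliton resolution for the focusing modified KdV equation with arbitrary integrable data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain pointwise long-time asymptotics for the focusing mKdV equation for every real initial datum in $L^1(\R)$. No weight, smoothness, smallness or genericity is assumed. A single formula, made of solitons, breathers and a modulated Painlev\'e~II wave, holds uniformly on the line away from a compact null set of velocities. The error is bounded by an explicit linear functional of $|u_0|$. The exceptional set is empty for generic data, and the result fails near each of its points. The proof is a $\dbar$ steepest descent argument in which the Jost functions are transported along the linear characteristics. As a consequence, multi-solitons and breathers are asymptotically stable in $L^1$.
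\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider real solutions of the focusing modified Korteweg--de Vries equation
\begin{equation}\label{mkdv}
u_t+u_{xxx}+6u^2u_x=0,\qquad u(\cdot,0)=u_0,\qquad (x,t)\in\R\times\R^+ .
\end{equation}
Schwartz data give global Schwartz solutions; see \cite{Kato,KPV} for the classical theory. By Harrop-Griffiths--Killip--Vi\c{s}an \cite{HKV}, the solution map extends continuously to $H^s(\R)$ for every $s>-\frac12$.

For large times one expects solitons moving to the right, breathers moving in both directions, and radiation. The radiation was computed for the defocusing equation by Deift--Zhou \cite{DZ93}; see \cite{ChL} for higher order terms and \cite{CL2} for weighted $L^2$ data. Small weighted data were treated without integrability in \cite{HN,GPR,HG}.

For \eqref{mkdv}, Chen and Liu \cite{CL} proved a pointwise soliton resolution theorem with explicit radiation. They assume that $u_0\in H^2$, that $xu_0\in L^2$, and that $u_0$ is generic: there are no spectral singularities, and the eigenvalues are simple, finite in number and have distinct velocities. Their errors are $O(t^{-3/4})$ in the oscillatory region, $O(t^{-1/2+})$ in the self-similar region and $O(t^{-1})$ in the soliton region. They lower the smoothness to $H^{1/4}$ by approximation, and state an extension to $\langle x\rangle^su_0\in L^2$ with $s>\frac12$. Related results for the cubic Schr\"odinger equation are in \cite{DZ03,CP,BJM}, and in \cite{Kam} for data with real spectral singularities.

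Here we remove the weight, the smoothness and the genericity together, and keep the pointwise and explicit nature of the conclusion. The only hypothesis is $u_0\in L^1$, a space whose norm is invariant under the scaling of \eqref{mkdv}. Infinitely many eigenvalues, multiple eigenvalues, equal velocities and arbitrary spectral singularities are allowed. We prove
\[
u=u_\sol+u_\rad+O(\cE)
\]
with one formula that covers the three regions and the transitions between them. It holds whenever $x/t$ stays away from the group velocities of the spectral singularities, and we show that none of these velocities can be included. For the generic data of \cite{CL} with $xu_0\in L^2$, the formula holds on the whole line and the three errors become $o(t^{-3/4})$, $o(t^{-1/2})$ and $o(t^{-1})$.

The usual $\dbar$ method \cite{MM,DM} extends the reflection coefficient off the real axis, and so needs some smoothness of it. We extend the Jost functions instead. Near a real point $\xi$ we use the transfer matrix of the Lax pair from $(x+12t\xi^2,0)$ to $(x,t)$, that is, along the linear characteristic of frequency $\xi$. Its $\dbar$ derivative is controlled by $|u_0(x+12t\xi^2)|$, and this is why $L^1$ suffices.

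Several ingredients are borrowed. Cutting off the potential to bypass spectral singularities is due to Zhou \cite{Z1}, and entire transfer matrices enter the Riemann--Hilbert problem of Bilman--Miller \cite{BM}. The use of a multi-soliton outer model follows \cite{BJM}. Modulated self-similar solutions go back to Segur--Ablowitz \cite{SA}. For the defocusing Schr\"odinger equation in $L^2$, X.~Chen \cite{XC} showed that modified scattering with a fixed profile can fail; our formula likewise contains a time-dependent correction.

\subsection{Notations}
We write $z=\xi+i\eta$, $f^*(z)=\overline{f(\bar z)}$, $x_+=\max(x,0)$ and $\langle x\rangle=(1+x^2)^{1/2}$. The Pauli matrices are $\sigma_1,\sigma_2,\sigma_3$, and $|A|$ is the Frobenius norm. Put $\theta=xz+4tz^3$ and
\[
\widehat A=e^{-i\theta\sigma_3}Ae^{i\theta\sigma_3},\qquad
\cL[f]=\mat10{fe^{2i\theta}}1,\qquad \cU[f]=\mat1{fe^{-2i\theta}}01 .
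\]
A matrix function is \emph{symmetric} if $F(\bar z)=\sigma_2\overline{F(z)}\sigma_2$. A continuous function on $\overline{\C^+}$ whose values on $\R$ are real linear combinations of $SU(2)$ matrices has a continuous symmetric extension to $\C$.

\subsection{Scattering data and the Riemann--Hilbert problem}
Equation \eqref{mkdv} is the compatibility condition of
\begin{equation}\label{lax}
\begin{aligned}
\Psi_x&=-i(z\sigma_3+u\sigma_2)\Psi,\\
\Psi_t&=-i\big((4z^3-2zu^2)\sigma_3+(4z^2u-2u^3-u_{xx})\sigma_2+2zu_x\sigma_1\big)\Psi .
\end{aligned}
\end{equation}
For $u_0\in L^1$, the scattering matrix of the interval $[y',y]$ is defined by $S_{[y',y']}=I$ and
\begin{equation}\label{S}
\partial_yS_{[y',y]}=u_0(y)\mat0{-e^{2iyz}}{e^{-2iyz}}0S_{[y',y]},\qquad
S_{[y',y]}=\mat{a_{[y',y]}}{-b^*_{[y',y]}}{b_{[y',y]}}{a^*_{[y',y]}} .
\end{equation}
Unbounded intervals are obtained as limits; the estimates we need are in Appendix~\ref{app}. Let $a=a_\R$, $b=b_\R$ and $r=b/a$. The function $a$ is analytic in $\C^+$, continuous and bounded by $1$ on $\overline{\C^+}$, and tends to $1$ at infinity. Moreover $a(0)=\cos\int u_0$ and $b(0)=\sin\int u_0$.

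The zeros $z_j=\xi_j+i\eta_j$ of $a$ in $\C^+$, repeated according to multiplicity, are the \emph{eigenvalues}. The \emph{velocity} of $z_j$ is $4\eta_j^2-12\xi_j^2$. The real zeros of $a$ are the \emph{spectral singularities}. They form a compact null set, and hence so does the set of \emph{singular velocities}
\[
\cV=\{-12k^2:\ k\in\R,\ a(k)=0\}.
\]
For an open dense set of data, $\cV$ is empty \cite{BC}. We denote by $\mu\ge0$ the singular measure in the canonical factorization of $a$. Thus $\log|a|$ is the logarithm of the modulus of a Blaschke product, plus the Poisson integral of $\log|a(k)|\,dk-d\mu(k)$.

If $\int_{|y|>L}|u_0|\le\frac12$, the functions
\begin{equation}\label{rpm}
r_+=\frac{b_{(-\infty,L]}}{a\,a_{[L,\infty)}},\qquad r_-=\frac{b^*_{[-L,\infty)}}{a\,a_{(-\infty,-L]}}
\end{equation}
are meromorphic in $\C^+$. The principal parts of $r_+$ do not depend on $L$. At a simple eigenvalue, its residue is the usual norming constant.

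Now let $u_0\in C_c^\infty$. Let $T(x,t;y;z)$ be the solution of \eqref{lax} that equals $I$ at $(y,0)$, and set
\[
\Phi_y(z)=T(x,t;y;z)\,e^{i(\theta-yz)\sigma_3}.
\]
This matrix is entire and symmetric, has determinant one, and lies in $SU(2)$ for real $z$. Also
\begin{equation}\label{cocycle}
\Phi_{y'}=\Phi_y\,\widehat S_{[y',y]} .
\end{equation}
For $y$ beyond the support of $u_0$ we obtain the normalized Jost matrices $\Phi_{\pm\infty}$ of $u(\cdot,t)$. The Beals--Coifman solution in $\C^+$ is therefore
\[
M=(\Phi_{-\infty}e_1/a,\ \Phi_\infty e_2)=\Phi_\infty\cL[r].
\]
It satisfies $M=I+O(1/z)$ and $u(x,t)=-2i\lim zM_{12}$.

\subsection{Solitons, breathers and self-similar solutions}\label{special}
Let $\Lambda\subset\C^+$ be finite and let $c$ be meromorphic near $\Lambda$. There is a unique symmetric rational matrix $m^\sol$, with poles only in $\Lambda\cup\overline\Lambda$ and $m^\sol(\infty)=I$, such that $m^\sol\cL[-c]$ is analytic at $\Lambda$ (see Lemma~\ref{model}). We call it the \emph{soliton matrix} of $(\Lambda,c)$, and we call $-2i\lim zm^\sol_{12}$ its reflectionless solution. In our applications $c(-\bar z)=\overline{c(z)}$. One simple imaginary pole then gives a soliton, and one pair of simple poles $z_j,-\bar z_j$ gives a breather.

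For $\rho\in\R$ let $P_\rho$ be the solution of
\[
P''=yP-2P^3,\qquad P(y)\sim\rho\operatorname{Ai}(y)\quad(y\to+\infty),
\]
and let $w_\rho(x)=(3t)^{-1/3}P_\rho(x/(3t)^{1/3})$. We use the following known facts \cite{IK,DZ95,FIKN}; for the last one see also \cite[\S32.11]{DLMF}.
\begin{itemize}
\item[(P1)] $P_\rho$ is real and global, and depends continuously on $\rho$ in $C^1_{\rm loc}$. One has $\int_y^\infty P_\rho^2=P_\rho'^2-yP_\rho^2+P_\rho^4$.
\item[(P2)] There is an entire symmetric matrix $\Psi^P$ of determinant one, with $\Psi^P(-z)=\sigma_2\Psi^P(z)\sigma_2$, such that $\Psi^Pe^{-i\theta\sigma_3}$ solves \eqref{lax} for $u=w_\rho$. It has an expansion $I+m_1/z+m_2/z^2+\cdots$ in $|\arg(\pm z)|\le\pi/6$, and $\Psi^P\cL[\rho]$ has the same expansion in $\pi/6\le\arg z\le5\pi/6$. Also $m_1\to0$ as $x\to+\infty$.
\item[(P3)] For $\rho\neq0$ and $\nu=\frac1{2\pi}\log(1+\rho^2)$, as $y\to+\infty$,
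\[
P_\rho(-y)=\frac{\operatorname{sgn}(\rho)\sqrt{2\nu}}{y^{1/4}}
\sin\Big(\tfrac23y^{3/2}+\nu\log(8y^{3/2})-\tfrac\pi4-\arg\Gamma(i\nu)\Big)+O\Big(\frac{\log y}{y^{5/4}}\Big).
\]
\end{itemize}

\subsection{Main results}
For $u_0\in L^1$, the solution $u$ is defined as the pointwise limit of the solutions with data $u_0^n\in C_c^\infty$, where $u^n_0\to u_0$ in $L^1$. Proposition~\ref{flow} shows that this limit exists and solves \eqref{mkdv} for $t>0$. It is the usual solution whenever $u_0$ also belongs to some $H^s$ with $s>-\frac12$.

\subsubsection{Long-time asymptotics}
Fix $\epsilon>0$, $C_0\ge12$ and $\beta\in(0,1)$. We call $(x,t)$ \emph{admissible} if $\dist(x/t,\cV)\ge\epsilon$. Consider the regions
\[
\text{I: } x<-C_0t^{1/3},\qquad \text{II: } -C_0t^{1/3}\le x<\epsilon t,\qquad \text{III: } x\ge\epsilon t .
\]
For large $t$, Region II has admissible points only if $a(0)\ne0$. In Region I let $z_0=\sqrt{-x/(12t)}$ and $\nu=-\frac1\pi\log|a(z_0)|$. In Regions II and III let $z_0=\nu=0$. Put
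\[
h(\xi)=(t|\xi|+t^{2/3})^{-1/2},\qquad h_0=h(z_0),\qquad L=1/h_0 .
\]

\emph{The scalar factor.} The characteristic of frequency $\xi$ through $(x,t)$ starts at $\theta'(\xi)=x+12t\xi^2$. Set
\begin{equation}\label{Yf}
\begin{aligned}
Y(\xi)&=\max(L,\theta'(\xi)),& f(z)&=\log a_{[Y(\xi),\infty)}(z)&&\text{if }|\xi|\ge z_0,\\
Y(\xi)&=\min(-L,\theta'(\xi)),& f(z)&=-\log a_{(-\infty,Y(\xi)]}(z)&&\text{if }|\xi|<z_0 .
\end{aligned}
\end{equation}
Fix a small $\eta_*>0$ that is not the imaginary part of an eigenvalue. Let $\Lambda$ be the finite set of eigenvalues with $\eta_j>\eta_*$, and let $\Pi=\{|\xi|<z_0,\ 0<\eta<\eta_*\}$. In $\C^+$ define
\begin{gather*}
p(z)=\prod_{z_j\in\Pi}\frac{z-z_j}{z-\bar z_j}\,
\exp\Big(\frac1{\pi i}\int_{-z_0}^{z_0}\frac{\log|a(k)|\,dk-d\mu(k)}{k-z}\Big),\\
D(z)=\exp\Big(\frac{2z}{\pi i}\int_0^\infty\frac{\Real f(k)}{k^2-z^2}\,dk\Big),\qquad
\delta=pD,\qquad \delta_0=\Big(\frac{z-z_0}{z+z_0}\Big)^{i\nu},\qquad \Delta=\frac\delta{\delta_0},
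\end{gather*}
and let $\Delta_*=e^{i\arg\Delta(z_0+ih_0)}$. The factor $D$ accounts for the distant part of the data that has not yet crossed the point $x$.

\emph{Solitons and breathers.} Let $m^\sol$ be the soliton matrix of $(\Lambda,r_+\delta^2)$, and let $u_\sol$ be its reflectionless solution. For simple eigenvalues, this means that the norming constants are multiplied by $\delta(z_j)^2$.

\emph{Radiation.} In Region I write
\[
r(z_0)\Delta_*^2=\rho\,e^{2i\ell z_0},\qquad \rho\in\R,\qquad |2\ell z_0|\le\pi/2 .
\]
In Region II let $\rho=\tan\int u_0$ and $\ell=0$. In Region III let $\rho=\ell=0$. With
\[
w=w_\rho(x+\ell),\qquad w'=w_\rho'(x+\ell),\qquad \kappa=\int_{x+\ell}^\infty w_\rho^2-4\nu z_0,
\]
we set
\begin{equation}\label{urad}
Q(z)=\frac i4\cdot\frac{2z(w\sigma_1+\kappa\sigma_3)-w'\sigma_2}{z^2-z_0^2},\qquad
u_\rad=-2i\sum_{z\in\{\pm z_0\}}\Res_z\big(m^\sol Q\,(m^\sol)^{-1}\big)_{12}.
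\end{equation}
If $\Lambda$ is empty, then $u_\rad=w$.

\emph{The error.} Let $\cA_t(x)=t^{-1/3}A(x/t^{1/3})$, where $A(X)=\langle X\rangle^{-1/4}$ for $X\le0$ and $A(X)=e^{-\sqrt X}$ for $X\geq0$. This is an envelope of the Airy kernel, and it is comparable to $h_0$ for $x\le0$. Define
\[
\cE(x,t)=\int_\R\min(1,h_0\langle y\rangle)^\beta\,\big(\cA_t(x)+\cA_t(x-y)\big)\,|u_0(y)|\,dy .
\]

\begin{theorem}\label{main}
Let $u_0\in L^1(\R)$ be real, and let $\eta_*$ be sufficiently small in terms of $u_0$ and $\epsilon$. There are $C$ and $t_0$ such that, at all admissible points with $t\ge t_0$,
\[
|u-u_\sol-u_\rad|\le C\,\cE(x,t),\qquad |u_\rad|\le C\cA_t(x).
\]
If $a$ has no real zeros, this holds for all $x\in\R$, and $\Lambda$ may be taken to contain all eigenvalues.
\end{theorem}

\begin{corollary}\label{rates}
\emph{(i)} For every $u_0\in L^1$ one has $\sup_x\cE=o(t^{-1/3})$. For each $v\ne0$,
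\[
\frac1T\int_T^{2T}t\,\cE(vt,t)^2\,dt\to0\qquad(T\to\infty).
\]
\emph{(ii)} Let $\langle y\rangle^su_0\in L^2$ with $\frac12<s<\frac32$, and take $\beta>s-\frac12$. Then $\cE=o(h_0^{s+1/2})$ uniformly in $x\in\R$, and $\cE=o(t^{-s})$ in Region III.
\end{corollary}

Along rays the formula takes a familiar form. Let $B_v$ be the product of $(z-z_j)/(z-\bar z_j)$ over those $z_j\in\Lambda$ whose velocity exceeds $v$.

\begin{corollary}\label{rays}
Let $u_0\in L^1$ and $v\notin\cV$, and let $\epsilon$ and $\eta_*$ be small. On the ray $x=vt$, the function $u_\sol$ is exponentially close to the reflectionless solution formed from the eigenvalues of velocity $v$, with $c=r_+\delta^2B_v^2$. If there is no such eigenvalue, the following hold.
\begin{itemize}
\item[(i)] If $v>0$, then $u(vt,t)=O(\cE)$.
\item[(ii)] If $v=0$, then $u(x,t)=w_\rho(x)+O(\cE)$ for $|x|\le C_0t^{1/3}$, where $\rho=\tan\int u_0$.
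\item[(iii)] If $v<0$, then
\[
u(vt,t)=\sqrt{\frac\nu{3tz_0}}\,\sin\big(16tz_0^3+\nu\log(192tz_0^3)-\phi\big)+O(\cE),
\]
where $\phi=\frac\pi4+\arg\Gamma(i\nu)+\arg\big(r(z_0)\Delta_*^2B_v(z_0)^2\big)$. The leading term is zero if $\nu=0$.
\end{itemize}
\end{corollary}

When $xu_0\in L^2$, the parameters can be taken constant along each ray, as in \cite{CL}; see Remark~\ref{constant}. The next result shows that $\cV$ is exactly the set that must be excluded.

\begin{theorem}\label{sharp}
Let $u_0\in L^1$. If $v<0$ is neither singular nor the velocity of an eigenvalue, then
\[
\lim_{T\to\infty}\frac1T\int_T^{2T}\frac{u(vt,t)^2}{\cA_t(vt)^2}\,dt=\frac1{\sqrt3\,\pi}\log\frac1{|a(z_0)|},\qquad z_0=\sqrt{-v/12}.
\]
Consequently, in no neighborhood of a singular velocity does the bound $|u-u_\sol|\le C(\cA_t+\cE)$ hold for large $t$ on almost every ray with a single constant $C$.
\end{theorem}

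We do not determine the asymptotics on the singular rays themselves.

\subsubsection{Asymptotic stability}
Let $u_N$ be an integrable potential with $b\equiv0$ and $N\geq0$ eigenvalues. This includes every multi-soliton and multi-breather, with multiple poles and equal velocities allowed.

\begin{corollary}\label{stab}
If $\|u_0-u_N\|_{L^1}<\pi/2$, then $u_0$ has exactly $N$ eigenvalues, and Theorem~\ref{main} holds on the whole line. The eigenvalues tend to those of $u_N$ as $\|u_0-u_N\|_{L^1}\to0$. The radius $\pi/2$ cannot be increased.
\end{corollary}

\section{Conjugation}\label{conj}

We may assume $u_0\ne0$. Let
\[
\omega(\tau)=\int\min(1,\tau\langle y\rangle)^\beta|u_0(y)|\,dy,\qquad \omega_0=\omega(h_0).
\]
Then $\omega$ is nondecreasing, $\omega(0+)=0$, and $\omega(\tau)/\tau^\beta$ is nonincreasing. In particular,
\begin{equation}\label{omega}
\omega(h_0+\tau)\le\omega_0(1+\tau/h_0),\qquad h_0\lesssim\omega_0,\qquad \int_{|y|\ge L}|u_0|\le\omega_0,\qquad \omega_0\cA_t(x)\le\cE .
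\end{equation}

There is $\epsilon_1\in(0,1)$ such that, at every admissible point of Regions I and II with $t$ large,
\begin{equation}\label{disc}
|a(z)|\ge\epsilon_1\qquad\text{for }z\in\overline{\C^+},\ |z\mp z_0|\le2\epsilon_1 .
\end{equation}
We require $\eta_*\le\min(\epsilon_1/4,\sqrt\epsilon/5)$. Choose $\lambda\in(0,\frac12]$ so that $a$ has no zeros in the \emph{band} $\eta_*\le\eta\le(1+\lambda)\eta_*$. Let $\gamma$ be the boundary of a union of disjoint closed discs above the band that contain $\Lambda$ in their interiors.

In Sections~\ref{conj}--\ref{dbarsec}, implicit constants depend only on $\epsilon,C_0,\beta,\epsilon_1,\eta_*,\lambda,\gamma$, the number of eigenvalues in $\Lambda$, a lower bound for $|a|$ on the band and on $\gamma$, and upper and lower bounds for $\|u_0\|_{L^1}$. We assume that $1/t$ and $\omega(t^{-1/3})$ are small in terms of these. The functions $a,b,r_\pm,f,\Delta$ satisfy $F(-\bar z)=\overline{F(z)}$, so it suffices to make estimates for $\xi\ge0$.

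\begin{lemma}\label{scalar}
Let $u_0\in L^1$.
\begin{itemize}
\item[(i)] $|p|\simeq1$ on $\C^+\setminus\Pi$, and $|a/p|\simeq1$ on $\Pi$ and on the band. Also $|D|\simeq|\delta_0|\simeq1$ on $\C^+$.
\item[(ii)] In Regions I and II, $\big|\log|\Delta(z)|\big|\lesssim\omega(h_0+|z-z_0|)$ for $|z-z_0|\le\frac32\epsilon_1$. If $|z-z_0|\le\epsilon_1$ and $\eta\gtrsim h_0+|z-z_0|$, then
\[
|\Delta(z)-\Delta_*|\lesssim\omega_0(1+|z-z_0|/h_0).
\]
\item[(iii)] $|\rho|\lesssim1$, $|\ell|\le L$ and $|\rho\ell|h_0\lesssim\omega_0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Both $p$ and $q=a/p$ are partial canonical factors of $a$, so their moduli lie between $|a|$ and $1$. Hence both are bounded below near $\pm z_0$ and on the three nonreal sides of $\Pi$. The function $p$ has no zeros in $\C^+\setminus\Pi$, and it continues analytically with modulus one across $\{|k|>z_0\}\cup\{\infty\}$. The function $q$ has no zeros in $\Pi$, and it continues analytically with modulus one across $(-z_0,z_0)$. The minimum modulus principle gives the bounds on $p$ and $q$.

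Next, $\log|D|$ is the Poisson integral of the even function $\Real f$, and $f=O(\omega_0^2)$ by \eqref{A1}. Finally $e^{-\pi\nu}\le|\delta_0|\le1$.

(ii) Write $\log|p/\delta_0|$ as the Poisson integral of $\log|a(k)/a(z_0)|$ over $\{|k|<z_0,\ |k-z_0|<2\epsilon_1\}$, plus a remainder. By \eqref{A2}, the density is
\[
O(\omega(|k-z_0|))=O\big(\omega(|z-z_0|)(1+|k-\xi|/\eta)^\beta\big).
\]
Since $\beta<1$, its Poisson integral is $O(\omega(|z-z_0|))$. The remainder is the difference of two functions that are harmonic in the half-disc \eqref{disc}, take values in $[\log\epsilon_1,0]$, and vanish on the diameter. It is therefore $O(\eta)$ on the smaller half-disc. Together with $\log|D|=O(\omega_0)$, this proves the first claim.

In the convex set of the second claim, the gradient estimate for harmonic functions and \eqref{omega} give $|(\log\Delta)'|\lesssim\omega_0/h_0$. We integrate from $z_0+ih_0$.

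(iii) Only Region I needs an argument. There $z_0>t^{-1/3}\ge h_0$, so $|\ell|\le L$. Also $|\rho\ell|z_0\lesssim|\Imag(r(z_0)\Delta_*^2)|$, and we must bound the right side by $C\omega_0z_0/h_0$. If $z_0\ge\epsilon_1/2$, this follows from $h_0\lesssim\omega_0$. Otherwise compare $r(z_0)$ with $r(0)$ by \eqref{A2}, and $\Delta_*$ with $\Delta(iz_0)$ by (ii). Both $r(0)$ and $\Delta(iz_0)$ are real, so the bound follows.
\end{proof}

The proof uses only $|2\ell z_0|\le2$, which will be convenient in Section~\ref{approx}. Set
\[
r^\sharp(z)=\rho e^{2i\ell z},\qquad a_0=(1+\rho^2)^{-1/2},\qquad \Delta_+=\Delta,\qquad \Delta_-=a_0\Delta/a .
\]
In Region II we have $\Delta_*=1$, since $D>0$ on the imaginary axis. Thus, in Regions I and II,
\begin{equation}\label{match}
a_0=|a(z_0)|,\qquad r^\sharp(z_0)=r(z_0)\Delta_*^2 .
\end{equation}
From now on the sign $+$ refers to $|\xi|\ge z_0$, and the sign $-$ to $|\xi|<z_0$.

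\section{Deformation along characteristics}\label{deform}

Until the end of Section~\ref{dbarsec} we assume $u_0\in C_c^\infty$. Following \cite{Z1}, we introduce
\[
N_+=\Big(\frac{\Phi_Le_1}{a_{[L,\infty)}},\ \Phi_\infty e_2\Big),\qquad
N_-=\Big(\Phi_{-\infty}e_1,\ \frac{\Phi_{-L}e_2}{a_{(-\infty,-L]}}\Big).
\]
They are analytic in $\overline{\C^+}$ and have determinant one. Taking determinants of pairs of columns in \eqref{cocycle} gives
\begin{equation}\label{MN}
M=N_+\cL[r_+],\qquad Ma^{\sigma_3}=N_-\,\cU[r_-].
\end{equation}
With $Y=Y(\xi)$, formula \eqref{cocycle} also gives
\begin{equation}\label{factor}
\begin{aligned}
N_+&=\Phi_Y\;\cU\Big[\frac{b^*_{[Y,\infty)}}{a_{[Y,\infty)}}\Big]\;e^{-f\sigma_3}\;\cL\Big[\frac{b_{[L,Y]}}{a_{[L,\infty)}a_{[Y,\infty)}}\Big],\\
N_-&=\Phi_Y\;\cL\Big[\frac{b_{(-\infty,Y]}}{a_{(-\infty,Y]}}\Big]\;e^{-f\sigma_3}\;\cU\Big[\frac{b^*_{[Y,-L]}}{a_{(-\infty,-L]}a_{(-\infty,Y]}}\Big].
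\end{aligned}
\end{equation}
Let $\psi$ be smooth, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Define $\widetilde N_\pm$ by multiplying the arguments of $\cL$ and $\cU$ in \eqref{factor} by $\psi(\eta/h(\xi))$. Then $\det\widetilde N_\pm=1$. Moreover $\widetilde N_\pm=N_\pm$ for $\eta\ge h(\xi)$, and $\widetilde N_\pm=\Phi_Ye^{-f\sigma_3}$ on $\R$.

\begin{lemma}\label{strip}
For $0<\eta\le h(\xi)$ one has $|\widetilde N_\pm^{-1}\dbar\widetilde N_\pm|\lesssim J(\xi)$, where
\[
J(\xi)=|Y'(\xi)u_0(Y(\xi))|+\frac1{h(\xi)}\int_{|y|\ge L}|u_0(y)|e^{-h(\xi)|y-\theta'(\xi)|}\,dy .
\]
Moreover
\[
\int J\,d\xi\lesssim\int_{|y|\ge L}|u_0|\le\omega_0,\qquad
\int hJ\,d\xi\lesssim\int_{|y|\ge L}\cA_t(x-y)|u_0(y)|\,dy\le\cE .
\]
\end{lemma}

\begin{proof}
Let $d=d(\xi)=\big||\xi|-z_0\big|$. Since $|h'|=\frac12th^3\le\frac12$, we have $h\le h_0+d/2$. In Region I we have $|\theta'|=12td(|\xi|+z_0)$ and $\frac12L^2\le tz_0\le L^2$. So $Y\ne\theta'$ only if $d\le h_0/6$, and always $|Y-\theta'|\le L$. In the other regions, $h\le h_0$ and $|Y-\theta'|\le(C_0+1)L$. Hence $h|Y-\theta'|\lesssim1$ in every case. Since
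\begin{equation}\label{imtheta}
\Imag\theta=\eta(\theta'(\xi)-4t\eta^2),
\end{equation}
it follows that $|e^{2i\theta}|\simeq e^{-2\eta Y}$ for $0\le\eta\le h$.

By \eqref{S} and \eqref{cocycle}, we then have $\Phi_Y^{-1}\partial_Y\Phi_Y=O(|u_0(Y)|)$. By \eqref{A1}, the other three factors of $\widetilde N_\pm$ are bounded. Their derivatives in $Y$ are $O(|u_0(Y)|)$, by \eqref{S} and \eqref{A0}. These terms give the first part of $J$. The gradient of the cutoff is $O(1/h)$ and is supported in $h/2\le\eta\le h$. There, by \eqref{A1}, the off-diagonal entries are bounded by a constant times $\int_{|y|\ge L}|u_0(y)|e^{-h|y-Y|}\,dy$. This gives the second part of $J$.

For the integrals of the first part, substitute $y=\theta'(\xi)$ and note that $h(\xi)\simeq\cA_t(x-y)$. For the second part we need
\[
\int e^{-h|x-y+12t\xi^2|}\,\frac{d\xi}h\lesssim1,\qquad \int e^{-h|x-y+12t\xi^2|}\,d\xi\lesssim\cA_t(x-y).
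\]
By scaling we may take $t=1$. Put $X=x-y$. If $X\ge-12$, then $1+h|X+12\xi^2|\gtrsim X_+^{3/4}+|\xi|^{3/2}$, and both bounds follow. If $X=-12\xi_1^2$ with $\xi_1>1$, put $\tau=\big||\xi|-\xi_1\big|$. Then $h|X+12\xi^2|\gtrsim\tau(\xi_1+\tau)^{1/2}$ and $1/h\lesssim(\xi_1+\tau)^{1/2}$. The two integrals are therefore $O(1)$ and $O(\xi_1^{-1/2})$.
\end{proof}

We shall use $M$ above a curve $\eta=H(\xi)$ and $\widetilde N_\pm$ below it. Let
\[
H=\min(\eta_*,\,h_0+d/2)\ \text{ in Regions I and II},\qquad H=\eta_*\ \text{ in Region III}.
\]
Then $h\le H$. By \eqref{disc}, every zero of $a$ with $\eta\ge H$ belongs to $\Lambda$. We call $\{H\le\eta\le(1+\lambda)H\}$ the \emph{layer}. In Region I we call $\{d\le h_0/50,\ 0\le\eta\le(1+\lambda)H\}$ the \emph{core}.

\begin{lemma}\label{phase}
In Regions I and II, for $0\le\eta\le\frac32H$,
\[
e^{2L\eta}|e^{\pm2i\theta}|\lesssim e^{-2\eta(x_++Ld/h_0)} .
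\]
In Region I, $Y=\pm L$ for $d\le h_0/25$, and $|\Imag\theta|\lesssim1$ on the core.
\end{lemma}

\begin{proof}
We have $4t\eta^2\le18L+\frac92td^2$ and $td(|\xi|+z_0)\ge\frac12Ld/h_0-L$. For $|\xi|\ge z_0$ we also have $\theta'\ge x_++12td(|\xi|+z_0)-C_0L$. For $|\xi|<z_0$ we have $-\theta'=12td(|\xi|+z_0)$. By \eqref{imtheta},
\[
\pm\Imag\theta\ge\eta\,(x_++3Ld/h_0-CL).
\]
The first claim follows, because $L\eta(C+1-2d/h_0)$ is bounded above when $\eta\le\frac32(h_0+d/2)$. In Region I, $|\theta'|\le25L^2d\le L$ for $d\le h_0/25$. This gives the other claims.
\end{proof}

Let $\chi_\uparrow$ be a smooth function of $\eta/H$, equal to $0$ below the layer and to $1$ above it. In Region I let $\chi_c$ be a smooth function of $d/h_0$, equal to $1$ for $d\le h_0/100$ and to $0$ for $d\ge h_0/50$. In the other regions let $\chi_c=0$. Both take values in $[0,1]$. We \emph{glue} matrices $F_\uparrow,F_c,F_\pm$ by the formula
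\begin{equation}\label{glue}
F=\chi_\uparrow F_\uparrow+(1-\chi_\uparrow)\big(\chi_cF_c+(1-\chi_c)F_\pm\big).
\end{equation}
The cutoffs have gradients $O(1/H)$, supported in the layer and the core. In Regions I and II the gluing errors will be measured by
\begin{equation}\label{Omega}
\Omega(z)=H^{-1}e^{-2h_0x_+-d/h_0}\,\mathbf 1_{\{|\eta|\le(1+\lambda)H\}} .
\end{equation}
It satisfies $\int\sup_\eta\Omega\,d\xi\lesssim1$ and $\|\Omega\|_{L^1(\C)}\lesssim\cA_t(x)$.

\section{The model Riemann--Hilbert problem}

\begin{problem}\label{prob}
Find a meromorphic matrix $m$ on $\overline{\C^+}$, with determinant one and poles only in $\Lambda$, such that:
\begin{enumerate}
\item $m$ is bounded near infinity, and $m(i\eta)\to I$ as $\eta\to\infty$;
\item $m\cL[-r^\sharp]\in SU(2)$ on $\R$;
\item $m\cL[-r_+\Delta^2]$ is analytic at $\Lambda$.
\end{enumerate}
\end{problem}

Let $m^P$ be the matrix $\Psi^P\cL[\rho]$ of (P2), with $x$ replaced by $x+\ell$. It solves the problem when $\Lambda$ is empty.

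\begin{lemma}\label{model}
Problem~\ref{prob} has a solution $m=\cB m^P$, where $\cB$ is rational and symmetric. Both $m$ and $m^\sol$ are $O(1)$ on $\gamma$ and for $0\le\eta\le(1+\lambda)\eta_*$. Also $m^P=O(1)$ on $\overline{\C^+}$.
\end{lemma}

\begin{proof}
A Riemann--Hilbert problem on finitely many disjoint circles off $\R$, with smooth jumps of determinant one that are invariant under Schwarz reflection, has a unique solution normalized at infinity \cite[Theorem 9.3]{Z2}. Apply this on $\gamma\cup\bar\gamma$, with the jump condition
\[
\cB_{\rm out}=\cB_{\rm in}\,m^P\cL[r_+\Delta^2](m^P)^{-1}\quad\text{on }\gamma .
\]
The outer part continues to a symmetric rational matrix $\cB$ of determinant one, and $\cB m^P$ solves the problem. Replacing $m^P$ by $I$ constructs the soliton matrices.

By condition (2), $|m|^2=2+\rho^2$ on $\R$. Let $B_\Lambda$ be the Blaschke product of the eigenvalues in $\Lambda$. Then $B_\Lambda m$ is bounded and analytic, so $|m|\le\sqrt{2+\rho^2}/|B_\Lambda|$ by the maximum principle. The same argument applies to $m^\sol$ and $m^P$.
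\end{proof}

The model counterparts of $N_\pm$ are
\begin{equation}\label{Psi}
\Psi_+=m\cL[-r^\sharp],\qquad \Psi_-=m\,a_0^{\sigma_3}\,\cU[-r^{\sharp*}]=\Psi_+\widehat{S^\sharp},\qquad
S^\sharp=a_0\mat1{-r^{\sharp*}}{r^\sharp}1 .
\end{equation}
Both lie in $SU(2)$ on $\R$. By Lemmas~\ref{phase} and~\ref{model} and $|\ell|\le L$, each $\Psi_\pm$ is $O(1)$ on its own side for $\eta\le(1+\lambda)H$, and on the core.

\begin{proposition}\label{expand}
We have $-2i\lim_{z\to i\infty}zm_{12}=u_\sol+u_\rad+O(h_0\cA_t(x))$ and $u_\rad=O(\cA_t(x))$.
\end{proposition}

\begin{proof}
In Region III, $m=m^\sol$ and $u_\rad=0$. Consider Regions I and II, and write $\cA=\cA_t(x)\lesssim h_0$. Let $\Psi^P_\pm$ be given by \eqref{Psi} with $m^P$ in place of $m$. Glue
\[
G_\uparrow=m^P\delta_0^{\sigma_3},\qquad G_c=I,\qquad G_+=\Psi_+^P\delta_0^{\sigma_3},\qquad G_-=\Psi_-^P(\delta_0/a_0)^{\sigma_3}.
\]
The last three lie in $SU(2)$ on their parts of $\R$, so $G$ has a continuous symmetric extension. It is bounded, and $|\dbar G|\lesssim\Omega$ by Lemma~\ref{phase}. Hence $G(z)=I+\frac1\pi\int\frac{\dbar G(\zeta)}{z-\zeta}\,dA(\zeta)$. We use
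\[
\frac1{z-\zeta}=\frac{z+\zeta}{z^2-z_0^2}+\frac{\zeta^2-z_0^2}{(z^2-z_0^2)(z-\zeta)},\qquad
\int|\zeta^2-z_0^2|\,\Omega\,dA\lesssim(z_0+h_0)h_0\cA .
\]
On $\gamma\cup\bar\gamma$ we have $|z^2-z_0^2|\gtrsim1+z_0^2$. Therefore
\[
G=I+\frac{zK_1+K_2}{z^2-z_0^2}+O(h_0\cA)\ \text{ on }\gamma\cup\bar\gamma,\qquad K_1=O(\cA),\quad K_2=O((z_0+h_0)\cA),
\]
where $K_1,K_2$ are the first two coefficients of $m^P\delta_0^{\sigma_3}$ at $i\infty$.

Insert the expansion (P2) into the first equation of \eqref{lax}. With $\kappa_0=\int_{x+\ell}^\infty w_\rho^2$, this gives $m_1=\frac i2(w\sigma_1+\kappa_0\sigma_3)$ and $(m_2)_{12}=\frac14(w\kappa_0-w')$. Since $\delta_0=1-2i\nu z_0/z+\cdots$, we get
\[
K_1=\tfrac i2(w\sigma_1+\kappa\sigma_3),\qquad (K_2)_{12}=\tfrac14(w\kappa-w').
\]
By the symmetry $z\mapsto-z$, the matrix $K_2$ is a combination of $I$ and $\sigma_2$. Since the determinant is one, $\operatorname{tr}K_2=-\det K_1$. Thus $K_2=-\frac i4w'\sigma_2+O(\cA^2)$. We conclude that
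\begin{equation}\label{wbound}
|w|+|\kappa|\lesssim\cA,\qquad |w'|\lesssim(z_0+h_0)\cA,
\end{equation}
and that $G=I+Q+O(h_0\cA)$ and $Q=O(\cA)$ on $\gamma\cup\bar\gamma$.

Let $F=\cB(m^\sol)^{-1}$ outside $\gamma\cup\bar\gamma$, and $F=\cB G(m^\sol)^{-1}$ inside. The matrix $\cB G=m\delta_0^{\sigma_3}$ satisfies the same pole conditions as $m^\sol$, so $F$ is analytic off the circles. Its jump is $m^\sol G(m^\sol)^{-1}=I+O(\cA)$. The Neumann series for this small-norm problem gives
\[
\lim z(F-I)=-\frac1{2\pi i}\oint_{\gamma\cup\bar\gamma}m^\sol Q(m^\sol)^{-1}\,dz+O(h_0\cA),
\]
with the circles oriented counterclockwise. Now $m=Fm^\sol m^P$ near $i\infty$. By the residue theorem,
\begin{equation}\label{urad2}
u_\rad=w+\frac1\pi\oint_{\gamma\cup\bar\gamma}\big(m^\sol Q(m^\sol)^{-1}\big)_{12}\,dz .
\end{equation}
Both claims follow.
\end{proof}

\section{The $\dbar$-problem}\label{dbarsec}

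Let $\cC F(z)=\frac1\pi\int\frac{F(\zeta)}{z-\zeta}\,dA(\zeta)$. The Fourier transform of the kernel in $\eta$ is bounded by $2$. Hence
\begin{equation}\label{mixed}
\|\cC F\|_{L^\infty_\xi L^2_\eta}\le2\|F\|_{L^1_\xi L^2_\eta}.
\end{equation}
We write $[W]=\int\sup_\eta|W|\,d\xi$.

\begin{lemma}\label{dbar}
Let $E$ be bounded and continuous on $\C$, with $E(i\eta)\to I$ as $\eta\to\infty$. Suppose that $\dbar E=EW$, where $W$ is supported in a horizontal strip and $[W]<\infty$. Then $E=I+\cC(EW)$. If $[W]\le\frac14$, then $|\lim_{z\to i\infty}z(E-I)|\lesssim\|W\|_{L^1}$.
\end{lemma}

\begin{proof}
The function $E-\cC(EW)$ is entire. By \eqref{mixed} and the mean value property it is bounded, and so it equals $I$. Let $X=\big\||E||W|^{1/2}\big\|_{L^2}$, which is finite. By Cauchy--Schwarz, $\|EW\|_{L^1_\xi L^2_\eta}\le[W]^{1/2}X$. Then \eqref{mixed} gives
\[
X\le\sqrt2\,\|W\|_{L^1}^{1/2}+2[W]X .
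\]
So $X\lesssim\|W\|_{L^1}^{1/2}$. The limit equals $\frac1\pi\int EW$, whose norm is at most $X\|W\|_{L^1}^{1/2}$.
\end{proof}

\begin{proposition}\label{compare}
For $u_0\in C_c^\infty$, we have $u(x,t)=-2i\lim_{z\to i\infty}zm_{12}+O(\cE)$.
\end{proposition}

\begin{proof}
Let $E$ be obtained by gluing
\[
E_\uparrow=M\Delta^{\sigma_3}m^{-1},\qquad E_\pm=\widetilde N_\pm\Delta_\pm^{\sigma_3}\Psi_\pm^{-1},\qquad E_c=\Phi_L\Delta_*^{\sigma_3}\Psi_+^{-1},
\]
where $\Delta_*$ is replaced by $\overline{\Delta_*}$ near $-z_0$.

\emph{Step 1: the separate pieces.} By \eqref{MN}, $M\Delta^{\sigma_3}=N_+\Delta^{\sigma_3}\cL[r_+\Delta^2]$. So the poles cancel, and $E_\uparrow$ is analytic for $\eta\ge H$.

On $\R$, the function $\Real f$ has compact support and is locally Lipschitz off the core. Hence $\Delta_\pm$ is continuous up to the real axis wherever $E_\pm$ is used, and $|\Delta_\pm|=e^{\Real f}$ there. For the sign $-$ we have used that $|a/p|=1$ and $|\delta_0|=a_0$ on $(-z_0,z_0)$. It follows that $E_\pm=\Phi_Y(\Delta_\pm e^{-f})^{\sigma_3}\Psi_\pm^{-1}$ lies in $SU(2)$ on $\R$, as does $E_c$.

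Thus $E$ has a continuous symmetric extension. It is bounded, because near infinity each piece is $M$ times a bounded matrix. Lemmas~\ref{scalar}(i) and~\ref{strip} give
\[
|E_\pm^{-1}\dbar E_\pm|\lesssim J(\xi)\mathbf 1_{\{\eta\le h\}} .
\]

\emph{Step 2: the layer.} Here $\widetilde N_\pm=N_\pm$. By \eqref{MN} and \eqref{Psi},
\begin{equation}\label{layer}
E_\uparrow=N_+\Delta^{\sigma_3}\cL[r_+\Delta^2-r^\sharp]\,\Psi_+^{-1}
=N_-\Delta_-^{\sigma_3}\,\cU[r_-\Delta_-^{-2}-r^{\sharp*}]\,\Psi_-^{-1}.
\end{equation}
In Regions I and II we claim that, on the layer,
\begin{equation}\label{mismatch}
|r_+\Delta^2-r^\sharp|+|r_-\Delta_-^{-2}-r^{\sharp*}|\lesssim e^{2L\eta}\,\omega_0(1+d/h_0).
\end{equation}
Let $\xi\geq0$ and suppose first that $|z-z_0|\le\epsilon_1$. Then $\eta\gtrsim h_0+|z-z_0|$ and $|z-z_0|\lesssim h_0+d$. By \eqref{A1}--\eqref{A3} and Lemma~\ref{scalar}, within the allowed error we may replace $r_+$ by $r(z_0)$, $r_-$ by $\overline{b(z_0)}/a(z_0)$, and $\Delta$ by $\Delta_*$, and we may freeze $a$, $r^\sharp$ and $r^{\sharp*}$ at $z_0$. Both differences then vanish by \eqref{match}. If $|z-z_0|>\epsilon_1$, then $z$ lies in the band and $d\gtrsim1$. The left side of \eqref{mismatch} is then $O(e^{2L\eta})$, while $\omega_0/h_0\gtrsim1$. This proves the claim.

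Since $\eta\ge h_0$ on the layer, Lemma~\ref{phase} now gives
\[
E_\pm^{-1}E_\uparrow=I+O\big(\omega_0e^{-2h_0x_+-d/h_0}\big).
\]

In Region III we have $r^\sharp=0$. On the layer, $4t\eta^2\le x/2$ and $2L\le x/2$. So \eqref{imtheta} and \eqref{layer} give
\[
|E_+^{-1}E_\uparrow-I|\lesssim e^{-\eta_*x/2-\xi^2}\lesssim\omega_0\cA_t(x)e^{-\xi^2}.
\]
In this region we let $\Omega=\cA_t(x)e^{-\xi^2}\mathbf 1_{\{|\eta|\le2\eta_*\}}$. It satisfies the two bounds stated after \eqref{Omega}.

\emph{Step 3: the core.} Here $|e^{2i\theta}|\simeq1$ and $Y=\pm L$. By \eqref{factor} and \eqref{A1}, both $N_\pm$ and $\widetilde N_\pm$ have the form $\Phi_{\pm L}(I+O(\omega_0))$; for $N_+$ this holds on the whole core. On the part of the layer inside the core, \eqref{layer}, \eqref{mismatch} and Lemma~\ref{scalar}(ii) give $E_c^{-1}E_\uparrow=I+O(\omega_0)$.

It remains to compare $E_c$ with $E_\pm$ for $h_0/100\le d\le h_0/50$. On the rectangle
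\[
0<\pm(\xi-z_0)<h_0/25,\qquad 0<\eta<2h_0,
\]
the function $\Delta_\pm e^{-f}$ is analytic. The logarithm of its modulus is $O(\omega_0)$ and vanishes on the base. By reflection and the gradient estimate, its value at a point of the overlap differs by $O(\omega_0)$ from its value at $\xi+ih_0$. With Lemma~\ref{scalar}(ii) we obtain, on the overlap,
\[
\Delta_+=\Delta_*+O(\omega_0),\qquad \Delta_-=a_0\Delta_*/a(z_0)+O(\omega_0).
\]
Hence $E_c^{-1}E_+=I+O(\omega_0)$. On the other side,
\[
E_c^{-1}E_-=\Psi_+\Delta_*^{-\sigma_3}\,\widehat S_{[-L,L]}\,(I+O(\omega_0))\,\Delta_-^{\sigma_3}\,(\widehat{S^\sharp})^{-1}\Psi_+^{-1}.
\]
By \eqref{A4} and Lemma~\ref{scalar}(iii), we may replace $S_{[-L,L]}$ by $S_\R(z_0)$ and $S^\sharp$ by $S^\sharp(z_0)$, with error $O(\omega_0)$. Finally,
\[
\Delta_*^{-\sigma_3}S_\R(z_0)\big(a_0\Delta_*/a(z_0)\big)^{\sigma_3}=S^\sharp(z_0),
\]
since by \eqref{match} these $SU(2)$ matrices have the same first column. So $E_c^{-1}E_-=I+O(\omega_0)$.

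\emph{Step 4: conclusion.} Any two pieces used at the same point differ by a right factor close to $I$. So $E$ is invertible. The derivatives of the weights in \eqref{glue} sum to zero. Steps 1--3 therefore show that $W=E^{-1}\dbar E$ satisfies
\[
|W|\lesssim J(\xi)\mathbf 1_{\{|\eta|\le h\}}+\omega_0\Omega .
\]
As $E$ is continuous, $\dbar E=EW$ holds across $\R$ in the sense of distributions. By Lemma~\ref{strip}, $[W]\lesssim\omega_0$ and $\|W\|_{L^1}\lesssim\cE$. Lemma~\ref{dbar} applies, and $\lim zE_{12}=\lim z(M_{12}-m_{12})$.
\end{proof}

Propositions~\ref{expand} and~\ref{compare}, together with \eqref{omega}, prove Theorem~\ref{main} for $u_0\in C_c^\infty$, with the uniformity described in Section~\ref{conj}.

\section{Approximation of integrable data}\label{approx}

\begin{proposition}\label{flow}
Let $u_0^n\in C_c^\infty$ converge to $u_0$ in $L^1$. The solutions $u^n$ are locally uniformly bounded on $\{t>0\}$ and converge there pointwise. The limit depends only on $u_0$ and solves \eqref{mkdv} in the sense of distributions for $t>0$. If also $u_0\in H^s$ with $s>-\frac12$, the limit is the solution of \cite{HKV}.
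\end{proposition}

\begin{proof}
Let $(x,t)$ range over a compact subset of $\{t>0\}$. Constants may depend on this set and on $u_0$, but not on $n$, which we take large. In this proof only, we fix $L$ with $\int_{|y|>L}|u_0^n|\le\frac12$ and use the first line of \eqref{Yf} for all $\xi$. Then $h|Y-\theta'|$ is still bounded, so the proof of Lemma~\ref{strip} applies to $\widetilde N_+$.

Fix $R>2t^{-1/3}$ such that $|a^n|\ge\frac12$ for $\eta\ge R/2$. For the datum $u_0^n$ put
\[
E_n=\widetilde N_+\,\cL[\psi(\eta/R)r_+]\,D^{\sigma_3}.
\]
This matrix is bounded, has determinant one, lies in $SU(2)$ on $\R$, and equals $MD^{\sigma_3}$ for $\eta\ge R$. Extend it symmetrically. Then $W_n=E_n^{-1}\dbar E_n$ is supported in $|\eta|\le R$, and $|W_n|\lesssim J_n(\xi)+e^{-c\xi^2}$ for some $c>0$.

The functions $J_n$ converge in $L^1(\R)$, by the integral bound of Lemma~\ref{strip}. The formula for $W_n$ involves only $Y'u_0^n(Y)$, the function $D$ and scattering data, so $W_n$ converges in $L^1(\C)$. Also $E_n=\Phi_0^nC_n$, where $\Phi_0^n$ is $\Phi_y$ at $y=0$ and the matrices $C_n^{\pm1}$ are locally bounded uniformly in $n$.

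Choose $R_1>R$ such that $\int_{|\xi|>R_1}\sup_\eta|W_n|\,d\xi\le\frac14$ for all $n$. Put
\[
X_n=\|E_n-I\|_{L^\infty_\xi L^2_\eta},\qquad \Theta_n(\tau)=\sup_{|z|\le\tau}|\Phi_0^n| .
\]
Split $E_n-I=\cC(E_nW_n)$ at $|\xi|=R_1$. By \eqref{mixed}, $X_n$ is finite and $X_n\le C\Theta_n(2R_1)+\frac12X_n$. The mean value property then gives
\[
\Theta_n(3R_1)\lesssim1+X_n\lesssim\Theta_n(2R_1).
\]
On the other hand, $\Phi_0^n$ is unitary on $\R$. The two-constants theorem in the upper and lower half-discs gives $\Theta_n(2R_1)\lesssim\Theta_n(3R_1)^\vartheta$ for some $\vartheta<1$. So $\Theta_n(3R_1)$ and $X_n$ are bounded.

It follows that $\Phi_0^n$ and $E_n$ are locally uniformly bounded, and that $u^n=-\frac{2i}\pi\int(E_nW_n)_{12}$ is bounded. Since $\dbar(E_nE_k^{-1})=E_n(W_n-W_k)E_k^{-1}$, we have
\[
|u^n-u^k|\lesssim\int|E_n|\,|E_k|\,|W_n-W_k|\,dA .
\]
The integral over $|\xi|>\tau$ is uniformly small for large $\tau$, by the bounds on $X_n$ and $W_n$. For fixed $\tau$, the integral over $|\xi|\le\tau$ tends to zero. Thus $u^n(x,t)$ converges.

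Interlacing two sequences shows that the limit depends only on $u_0$. The equation follows by dominated convergence. If $u_0\in H^s$, choose $u_0^n\to u_0$ in $L^1\cap H^s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $u_0^n\to u_0$ as above. Then $a^n\to a$ uniformly on $\overline{\C^+}$, and $\omega^n\to\omega$ uniformly. Choose $\epsilon_1$ so that \eqref{disc} holds for $u_0$ with lower bound $2\epsilon_1$. For large $n$, the same $\epsilon_1,\eta_*,\lambda,\gamma$ then serve for $u_0^n$ at all points admissible for $u_0$. So the estimates of the theorem hold for $u_0^n$ at these points, with $C$ and $t_0$ independent of $n$. We fix such a point and let $n\to\infty$.

Clearly $\cE_n\to\cE$, $\nu_n\to\nu$, and $D_n\to D$ locally uniformly in $\C^+$. We claim that $p_n\to p$. By Montel's theorem we may assume that $p_n\to\tilde p$ and $a^n/p_n\to\tilde q$ in $\C^+$. Then $\tilde p/p=q/\tilde q$, where $q=a/p$. By Lemma~\ref{scalar}(i) and reflection, the left side is bounded and analytic outside the rectangle $\{|\xi|\le z_0,\ |\eta|\le\eta_*\}$, and equals $1$ at infinity. The right side is bounded and analytic inside the rectangle. Both are analytic across its nonreal boundary points. The singularities at $\pm z_0$ are removable, so $\tilde p=p$ by Liouville's theorem.

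Hence $\Delta_*^n\to\Delta_*$, and $r_+^n\delta_n^2\to r_+\delta^2$ uniformly on $\gamma$. The ratio of the two soliton matrices solves a small-norm problem on $\gamma\cup\bar\gamma$. So $m_n^\sol\to m^\sol$ there, and $u_\sol^n\to u_\sol$.

In Region I with $r(z_0)\ne0$, we can choose $(\rho_n,\ell_n)\to(\rho,\ell)$, because the proof allows $|2\ell_nz_0|\le2$. If $r(z_0)=0$, then $\rho_n\to0$ and $\ell_n$ is bounded. In the other regions, $\rho_n\to\rho$ and $\ell_n=0$. In all cases (P1) and \eqref{urad2} give $u_\rad^n\to u_\rad$. Finally, $u^n\to u$ by Proposition~\ref{flow}.
\end{proof}

\section{Long-time asymptotics along rays}

\begin{proof}[Proof of Corollary~\ref{rates}]
(i) We have $\cE\le2t^{-1/3}\omega(t^{-1/3})$. Next, $\cA_t(x)\lesssim(t|x|)^{-1/4}$ for all $x$. So the mean of $t\cA_t(vt-y)^2$ over $[T,2T]$ is bounded uniformly in $y$. By Minkowski's inequality, the mean of $t\cE^2$ is $O(\omega(T^{-1/3})^2)$.

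(ii) Cauchy--Schwarz gives $\omega_0\lesssim h_0^{s-1/2}$. We have $\cA_t(x)+\cA_t(x-y)\lesssim h_0$, except in Region I for $y<x/2$. That range contributes an additional
\[
O\big(|x|^{-s}\,t^{-1/4}|x|^{1/4}\big)=O\big(h_0|x|^{1/2-s}\big)=O(h_0^{s+1/2}),
\]
since $|x|\gtrsim L$. In Region III, the term $\cA_t(x)$ and the range $y<x/2$ contribute less than any power of $t$. The range $y>x/2$ contributes $O(t^{-1/4}x^{1/4-s})=O(t^{-s})$.

These bounds are linear in $\|\langle y\rangle^su_0\|_{L^2}$, and they improve by a power for compactly supported data. As $\cE$ is a seminorm in $u_0$, density turns $O$ into $o$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rays}]
For small $\eta_*$, the eigenvalues outside $\Lambda$ have velocities close to $\cV$, and hence different from $v$. Let $x=vt+O(t^{1/3})$. In $c=r_+\delta^2B_v^2$ we may use a fixed $L$ for $r_+$, and $|\delta|\simeq1$ near $\Lambda$.

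At an eigenvalue of velocity at most $v$, the matrix $m^\sol B_v^{\sigma_3}\cL[-c]$ is analytic. At a faster one, $r_+B_v$ is analytic and nonzero by Appendix~\ref{app}, and multiplying out shows that $m^\sol B_v^{\sigma_3}\cU[-1/c]$ is analytic. Now $\Imag\theta=\eta\,(x-t(4\eta^2-12\xi^2))$. So these triangular factors are exponentially close to $I$ on small circles around the eigenvalues whose velocity is not $v$. By Lemma~\ref{model} and a small-norm argument, outside these circles $m^\sol B_v^{\sigma_3}$ differs from the soliton matrix of the remaining eigenvalues by a left factor exponentially close to $I$. This proves the first assertion and (i).

If no eigenvalue remains, then up to exponentially small terms
\[
u_\rad=\frac12\sum_{z\in\{\pm z_0\}}\Res_z\frac{2zw+iw'}{(z^2-z_0^2)B_v(z)^2}.
\]
For $v=0$ we have $B_v(0)^2=1$. So $u_\rad=w+O(|w'|)$, and (ii) follows from \eqref{wbound}. For $v<0$, with $\alpha=\arg B_v(z_0)$, the sum equals
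\[
w\cos2\alpha+\frac{w'}{2z_0}\sin2\alpha .
\]
Within a bounded distance of $x$, the Painlev\'e equation and \eqref{wbound} give $w_\rho''=-4z_0^2w_\rho+O(t^{-3/2})$. Hence $u_\rad=w_\rho(x+\ell+\alpha/z_0)+O(t^{-3/2})$. The number $|\rho|=|r(z_0)|$ is fixed along the ray. So (P3) gives (iii), with an additional error $O(t^{-1})=O(\cE)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
We first show that along the ray, $\Delta_*$ changes by $o(1)$ when $t$ runs over $[T,2T]$. For two such times the values of $Y(k)$ have ratio in $[\frac12,2]$. So the values of $f(k)$ differ by at most $C\int_{|y|\simeq|Y(k)|}|u_0|$. Here $|Y|\simeq T(h_0+d)(1+d)$. For fixed $y$, the set of $k$ with $|Y(k)|\simeq|y|$ therefore has bounded measure with respect to $dk/|k-z_0-ih_0|$. By Fubini's theorem, $\log D$ changes by $O(\omega_0)$ at a fixed point $z_0+ih_0$. Moving this point costs $O(\omega_0)$, by Lemma~\ref{scalar}(ii).

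Thus the square of the sine in Corollary~\ref{rays}(iii) has mean $\frac12+o(1)$. The error term is negligible by Corollary~\ref{rates}(i). Since $t\cA_t(vt)^2\to(\sqrt{12}\,z_0)^{-1}$, the limit is $\nu/\sqrt3$.

These rays form a set of full measure in $v<0$, and $u_\sol$ is exponentially small on each of them. The limit tends to infinity as $v$ approaches $\cV$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{stab}]
For real $k$, the map $y\mapsto(S^N_{(-\infty,y]})^{-1}S_{(-\infty,y]}$ is a path in the unit sphere $SU(2)$. It starts at $I$ and has speed $|u_0-u_N|$. Taking half the trace at its endpoint gives
\[
\Real\frac{a(k)}{a^N(k)}\ge\cos\|u_0-u_N\|_{L^1}>0 .
\]
So $a$ has no real zeros, and by the argument principle it has $N$ zeros in $\C^+$. Their convergence follows from Rouch\'e's theorem. Finally, $\int u_N\in\pi\mathbb Z$. Adding a nonnegative function of integral $\pi/2$ gives $a(0)=0$, and then Theorem~\ref{sharp} applies.
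\end{proof}

\begin{remark}\label{constant}
Let $\langle y\rangle u_0\in L^2$. Then $f=o(1/|Y|)$ by \eqref{A1}. On $\gamma$, it follows that $D-1$ is $O(t^{-1}\log t)$ on a ray $v<0$, is $O(t^{-2/3})$ for $|x|\le C_0t^{1/3}$, and is $o(t^{-1})$ on a ray $v>0$. Replacing $D$ by $1$ changes $m^\sol$ on $\gamma$, and $u_\sol$, by the same amounts.

For $v<0$ we also have $D(z_0+ih_0)=1+O(h_0)$. The proof of Lemma~\ref{scalar}(ii) gives $|(\log(p/\delta_0))'(z_0+i\eta)|\lesssim\omega(\eta)/\eta$. So $\Delta_*$ is within $o(h_0^{1/2})$ of the constant $\lim_{\eta\downarrow0}(p/\delta_0)(z_0+i\eta)$. Thus all parameters may be taken constant along rays, with errors $o(t^{-3/4})$, $o(t^{-1/2})$ and $o(t^{-1})$ in the three regions.
\end{remark}

\begin{remark}
Corollary~\ref{rates}(ii) gives $\sup_x\cE=o(t^{-1/6-s/3})$. This exponent for the error cannot be improved uniformly over bounded sets of data. Take $\varphi\in C_c^\infty$ with $\int\varphi=0$ and $(e^{-\partial_x^3}\varphi)(0)\ne0$, and let $u_0=R^{-s-1/2}\varphi(\cdot/R)$ with $R$ large. Then $\|\langle y\rangle^su_0\|_{L^2}\simeq1$, and $u_\sol=u_\rad=0$ at $x=0$. By scaling and smooth dependence on the data \cite{KPV}, $|u(0,t)|\simeq t^{-1/6-s/3}$ at $t=R^3$.
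\end{remark}

\appendix
\section{Estimates for the scattering data}\label{app}

Let $\eta\ge0$. By \eqref{S}, the quantity $|a_{[y',y]}|^2+|e^{2iyz}b_{[y',y]}|^2$ is nonincreasing in $y$. Differentiation in the left endpoint gives
\begin{equation}\label{A0}
\partial_{y'}a_{[y',y]}=u_0(y')e^{-2iy'z}b^*_{[y',y]},\qquad \partial_{y'}b^*_{[y',y]}=-u_0(y')e^{2iy'z}a_{[y',y]} .
\end{equation}
Hence, for an interval $\mathcal I$, we have $|a_{\mathcal I}|\le1$ and
\begin{equation}\label{A1}
|b_{\mathcal I}|\le\int_{\mathcal I}|u_0|e^{2\eta y}dy,\qquad |b^*_{\mathcal I}|\le\int_{\mathcal I}|u_0|e^{-2\eta y}dy,\qquad |a_{\mathcal I}-1|\le\Big(\int_{\mathcal I}|u_0|\Big)^2 .
\end{equation}

Iterating \eqref{S} expresses each entry as a series of integrals of $\pm e^{2iz\Sigma}\prod u_0(y_j)$ over $y_1>\dots>y_n$ in $\mathcal I$, where $\Sigma$ is an alternating sum of the $y_j$. We have $\Sigma\ge0$ for $a_{\mathcal I}$, $\Sigma\ge-\sup\mathcal I$ for $b_{\mathcal I}$, and $\Sigma\ge\inf\mathcal I$ for $b^*_{\mathcal I}$. The series therefore define all the functions used above for unbounded intervals. They also show that these functions depend continuously on $u_0\in L^1$, uniformly on $\overline{\C^+}$ in the case of $a_{\mathcal I}$. By density, $a\to1$ at infinity.

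Since $\min(1,\tau|\Sigma|)\le\sum_j\min(1,\tau\langle y_j\rangle)^\beta$, the same series give, for $z\in\overline{\C^+}$ and $k,k'\in\R$,
\begin{gather}
|a(z)-a(k)|\lesssim\omega(|z-k|),\qquad |b(k')-b(k)|\lesssim\omega(|k'-k|),\label{A2}\\
|b_{(-\infty,L]}(z)-b(k)|+|b^*_{[-L,\infty)}(z)-\overline{b(k)}|\lesssim e^{2L\eta}\,\omega(L^{-1}+|z-k|).\label{A3}
\end{gather}
If $|z-k|\le3/L$, the coefficient matrices in \eqref{S} for $(u_0\mathbf 1_{[-L,L]},z)$ and for $(u_0,k)$ differ by $O(\omega(1/L))$ in $L^1(dy)$. Gronwall's inequality gives
\begin{equation}\label{A4}
S_{[-L,L]}(z)=S_\R(k)+O(\omega(1/L)).
\end{equation}

Finally, the matrices $S$ are multiplicative over adjacent intervals. So replacing $L$ by $L'>L$ in \eqref{rpm} changes $r_+$ by the analytic function $b_{[L,L']}/(a_{[L,\infty)}a_{[L',\infty)})$. Also
\[
a=a_{[L,\infty)}a_{(-\infty,L]}-b^*_{[L,\infty)}b_{(-\infty,L]} .
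\]
The functions $a_{(-\infty,L]}$ and $b_{(-\infty,L]}$ have no common zero, since they are the components of a nonzero solution of \eqref{S}. Hence $b_{(-\infty,L]}$ does not vanish at an eigenvalue, and the order of the pole of $r_+$ equals the multiplicity.

\begin{thebibliography}{99}

\bibitem{BC} R. Beals and R. Coifman, \emph{Scattering and inverse scattering for first order systems}, Comm. Pure Appl. Math. 37 (1984).

\bibitem{BM} D. Bilman and P. D. Miller, \emph{A robust inverse scattering transform for the focusing nonlinear Schr\"odinger equation}, Comm. Pure Appl. Math. 72 (2019).

\bibitem{BJM} M. Borghese, R. Jenkins and K. McLaughlin, \emph{Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation}, Ann. Inst. H. Poincar\'e C 35 (2018).

\bibitem{ChL} C. Charlier and J. Lenells, \emph{Airy and Painlev\'e asymptotics for the mKdV equation}, J. London Math. Soc. 101 (2020).

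\bibitem{CL} G. Chen and J. Liu, \emph{Soliton resolution for the modified KdV equation}, arXiv:1907.07115; published in Ann. Inst. H. Poincar\'e C 38 (2021), 2005--2071.

\bibitem{CL2} G. Chen and J. Liu, \emph{Long-time asymptotics of the modified KdV equation in weighted Sobolev spaces}, Forum Math. Sigma 10 (2022).

\bibitem{XC} X. Chen, \emph{Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS}, arXiv:2608.02534.

\bibitem{CP} S. Cuccagna and D. Pelinovsky, \emph{The asymptotic stability of solitons in the cubic NLS equation on the line}, Appl. Anal. 93 (2014).

\bibitem{DZ93} P. Deift and X. Zhou, \emph{A steepest descent method for oscillatory Riemann--Hilbert problems. Asymptotics for the MKdV equation}, Ann. of Math. 137 (1993).

\bibitem{DZ95} P. Deift and X. Zhou, \emph{Asymptotics for the Painlev\'e II equation}, Comm. Pure Appl. Math. 48 (1995).

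\bibitem{DZ03} P. Deift and X. Zhou, \emph{Long-time asymptotics for solutions of the NLS equation with initial data in a weighted Sobolev space}, Comm. Pure Appl. Math. 56 (2003).

\bibitem{DM} M. Dieng and K. McLaughlin, \emph{Long-time asymptotics for the NLS equation via dbar methods}, arXiv:0805.2807.

\bibitem{FIKN} A. Fokas, A. Its, A. Kapaev and V. Novokshenov, \emph{Painlev\'e Transcendents: The Riemann--Hilbert Approach}, Amer. Math. Soc., 2006.

\bibitem{GPR} P. Germain, F. Pusateri and F. Rousset, \emph{Asymptotic stability of solitons for mKdV}, Adv. Math. 299 (2016).

\bibitem{HG} B. Harrop-Griffiths, \emph{Long time behavior of solutions to the mKdV}, Comm. Partial Differential Equations 41 (2016).

\bibitem{HKV} B. Harrop-Griffiths, R. Killip and M. Vi\c{s}an, \emph{Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$}, Forum Math. Pi 12 (2024).

\bibitem{HN} N. Hayashi and P. Naumkin, \emph{Large time behavior of solutions for the modified Korteweg--de Vries equation}, Int. Math. Res. Not. (1999).

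\bibitem{IK} A. Its and A. Kapaev, \emph{The method of isomonodromy deformations and connection formulas for the second Painlev\'e transcendent}, Math. USSR-Izv. 31 (1988).

\bibitem{Kam} S. Kamvissis, \emph{Long time behavior for the focusing nonlinear Schroedinger equation with real spectral singularities}, Comm. Math. Phys. 180 (1996).

\bibitem{Kato} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. 8 (1983).

\bibitem{KPV} C. Kenig, G. Ponce and L. Vega, \emph{Well-posedness and scattering results for the generalized Korteweg--de Vries equation via the contraction principle}, Comm. Pure Appl. Math. 46 (1993).

\bibitem{MM} K. McLaughlin and P. D. Miller, \emph{The $\dbar$ steepest descent method for orthogonal polynomials on the real line with varying weights}, Int. Math. Res. Not. (2008).

\bibitem{DLMF} F. W. J. Olver et al. (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge Univ. Press, 2010.

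\bibitem{SA} H. Segur and M. Ablowitz, \emph{Asymptotic solutions of nonlinear evolution equations and a Painlev\'e transcendent}, Physica D 3 (1981).

\bibitem{Z1} X. Zhou, \emph{Direct and inverse scattering transforms with arbitrary spectral singularities}, Comm. Pure Appl. Math. 42 (1989).

\bibitem{Z2} X. Zhou, \emph{The Riemann--Hilbert problem and inverse scattering}, SIAM J. Math. Anal. 20 (1989).

\end{thebibliography}

\end{document}
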